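\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\setmid}[2]{\{\, #1 \mid #2 \,\}}
\newcommand{\pf}{\noindent{\bf Proof.} }

\title{One-Sided Primitive Noetherian Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that primitivity is not left--right symmetric for noetherian rings. Over every field we construct a domain which is noetherian on both sides and has a faithful simple left module, but no faithful simple right module (\ref{thm:main}). It is obtained from a generalized Weyl algebra by adjoining central indeterminates and localizing. The construction needs only an automorphism of a commutative noetherian domain with a dense orbit which meets a hypersurface infinitely often in one direction and finitely often in the other (\ref{thm:general}). We give such an orbit in the affine plane in positive characteristic (\ref{prop:lech}) and build one over an arbitrary field (\ref{prop:anyfield}).
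\end{abstract}

\section{Introduction}

The Jacobson radical of a ring can be computed from the simple left modules or from the simple right modules, and the two answers agree. It is natural to hope that the same is true of the individual annihilators whose intersection is being taken. Let us recall the relevant term.

\begin{definition}
A ring is \emph{left primitive} if it has a faithful simple left module, and \emph{right primitive} if it has a faithful simple right module.
\end{definition}

Jacobson asked whether the two conditions are equivalent, and Bergman \cite{Bergman} showed that they are not. Jategaonkar \cite{Jategaonkar} then found a counterexample which is a principal ideal domain on one side. Both constructions use skew polynomials over a non-surjective endomorphism, and neither ring is noetherian on both sides. On the other hand, the two conditions do agree for the prime factors of many noetherian rings. This is so for all algebras satisfying the Dixmier--Moeglin equivalence on both sides, such as the enveloping algebras of finite dimensional complex Lie algebras; see the survey \cite{Bell-survey}. Whether they agree for every two-sided noetherian ring is a long-standing question (see the test problems in the appendix of \cite{GW}). To our knowledge, a one-sided chain condition is the most that earlier counterexamples achieve.

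Our main result answers the question.

\begin{theorem}\label{thm:main}
Let $k$ be any field. There is a $k$-algebra $A$ which is a left and right noetherian domain, and which is left primitive but not right primitive.
\end{theorem}

The method involves a central indeterminate, as does the study of extension of scalars by Bell, Farina, and Pendergrass-Rice \cite{BFP}. They compare an algebra with its extension to $k(t)$ by means of elements $a+tb$ and the specializations $t\mapsto\lambda$ \cite[\S 3]{BFP}. They also play primitivity off against the extended center, using Martindale's observation \cite{Martindale} that the latter acts on every faithful simple module \cite[\S 4]{BFP}. We use the center to select simple modules. If a central indeterminate $t$ is adjoined to a ring, then every faithful simple module must already be a vector space over $k(t)$, and so must vanish under each specialization of $t$. By inverting elements such as $(t-\lambda)+u$, for a suitable noncentral $u$, we arrange that this can happen only if $u$ has a kernel on the module. The problem is then to make the simple modules on which $u$ has a kernel behave differently on the two sides. The following commutative data accomplish this.

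\begin{definition}\label{def:system}
A \emph{one-sided system} $(R,\sigma,\mf{m},a)$ consists of a commutative noetherian domain $R$, an automorphism $\sigma$ of $R$, a prime ideal $\mf{m}$, and an element $a\in R$, such that
\begin{enumerate}
\item[(i)] $\bigcap_{n\in\Z}\sigma^{n}(\mf{m})=(0)$, and
\item[(ii)] the set $E=\setmid{n\in\Z}{\sigma^{n}(a)\in\mf{m}}$ is infinite and has least element $1$.
\end{enumerate}
We say the system is \emph{over $k$} if $R$ is a $k$-algebra and $\sigma$ is $k$-linear.
\end{definition}

\begin{theorem}\label{thm:general}
Let $(R,\sigma,\mf{m},a)$ be a one-sided system over $k$. Then $R$ embeds in a $k$-algebra $A$ which is a left and right noetherian domain, and which is left primitive but not right primitive.
\end{theorem}

Several standard ingredients enter the proof. The ring $A$ is a localization of a generalized Weyl algebra in the sense of Bavula \cite{Bavula} and Jordan \cite{Jordan}, and its faithful simple module is a familiar highest weight module. The use of localization to give simple modules over noetherian algebras transcendental endomorphisms goes back to Irving \cite{Irving}. Our first one-sided system is Lech's example \cite{Lech} showing that the Skolem--Mahler--Lech theorem fails in positive characteristic.

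In \S\ref{sec:scalars} we adjoin the central indeterminates and record their effect on a one-sided system. In \S\ref{sec:ore} we construct an Ore set and define $A$. We treat left modules in \S\ref{sec:left} and right modules in \S\ref{sec:right}, which together prove Theorem \ref{thm:general}. One-sided systems are produced in \S\ref{sec:examples}, and Theorem \ref{thm:main} follows.

Rings are associative and have an identity. Without a qualifier, the words \emph{noetherian} and \emph{Ore} refer to both sides.

\section{Extension of Scalars}\label{sec:scalars}

Until \S\ref{sec:examples} we fix a one-sided system $(R,\sigma,\mf{m},a)$ over $k$. Let $\lambda_1,\lambda_2,\ldots$ and $t$ be indeterminates, and write
\[
P_N=R[\lambda_1,\ldots,\lambda_N],\qquad P=\bigcup_N P_N .
\]
Let $\mathcal{U}\subseteq P$ be the multiplicatively closed set of polynomials whose coefficients generate the unit ideal of $R$, and put
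\[
S=P\,\mathcal{U}^{-1},\qquad T=S[t].
\]
We extend $\sigma$ to $S$ and $T$ by letting it fix $t$ and each $\lambda_m$. The next lemma is known \cite{GH}; we include the short proof.

\begin{lemma}\label{lem:nagata}
The rings $S$ and $T$ are noetherian.
\end{lemma}

\pf
By Cohen's theorem and the Hilbert basis theorem, it suffices to show that a prime ideal $Q$ of $P$ disjoint from $\mathcal{U}$ is finitely generated. If the coefficients of $f_1,\ldots,f_r\in Q\cap P_N$ together generated $R$, then $\sum_i\lambda_{N+i}f_i$ would lie in $Q\cap\mathcal{U}$. Hence $Q\subseteq\mf{n}P$ for some maximal ideal $\mf{n}$ of $R$. The ideals $(Q\cap P_N)P$ are finitely generated primes, and they form an ascending chain with union $Q$. Any finite strictly increasing subchain contracts, for large $N$, to a strictly increasing chain of primes inside $\mf{n}P_N$. By Krull's height theorem its length is at most the number of generators of $\mf{n}$. So the chain terminates.
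\qed

\medskip
The ideal $\mf{m}T$ is prime, and we let $\kappa$ be the field of fractions of $T/\mf{m}T$. It is convenient to view elements of $T$ as functions on $\Z$. For $f\in T$ and $n\in\Z$, let $f(n)$ denote the image of $\sigma^{n}(f)$ in $\kappa$. Thus $\sigma(f)(n)=f(n+1)$, and $a(n)=0$ if and only if $n\in E$. Set
\begin{align*}
\mf{p}_n&=\setmid{f\in T}{f(n)=0}=\sigma^{-n}(\mf{m})T,\\
G&=\setmid{f\in T}{f(n)\neq0\text{ for all }n\in\Z}.
\end{align*}
The set $G$ is multiplicatively closed, contains $\mathcal{U}$, and satisfies $\sigma(G)=G$. Note that a polynomial in $P[t]$ lies in $\mf{p}_n$ if and only if all of its coefficients lie in $\sigma^{-n}(\mf{m})$.

\begin{lemma}\label{lem:orbit}
\begin{enumerate}
\item[\rm(a)] If $f\in T$ and $f(n)=0$ for all sufficiently negative $n$, then $f=0$.
\item[\rm(b)] Let $\mf{q}$ be an ideal of $T$ with $a\in\mf{q}\subseteq\mf{p}_n$ for some $n$. Then $\sigma^{j}(\mf{q})\not\subseteq\mf{q}$ for all $j\neq0$. In particular, the ideals $\mf{p}_n$ are pairwise incomparable.
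\end{enumerate}
\end{lemma}

\pf
(a) Clearing denominators and taking coefficients, we may assume $f\in R$. Let $J_N$ be the ideal of elements of $R$ vanishing at every $n\leq N$. Then $J_N\subseteq J_{N-1}=\sigma(J_N)$. As $R$ is noetherian, one of these inclusions is an equality, and applying powers of $\sigma$ shows that all of them are. So each $J_N$ equals $\bigcap_{n}\sigma^{n}(\mf{m})=(0)$.

(b) If $\sigma^{j}(\mf{q})\subseteq\mf{q}$, then the chain $\mf{q}\subseteq\sigma^{-j}(\mf{q})\subseteq\sigma^{-2j}(\mf{q})\subseteq\cdots$ terminates, and so $\sigma^{j}(\mf{q})=\mf{q}$. Then $\sigma^{ij}(a)\in\mf{p}_n$, that is, $n+ij\in E$, for every $i\in\Z$. Since $E$ is bounded below, $j=0$. For the last assertion take $\mf{q}=\mf{p}_1$ and apply powers of $\sigma$.
\qed

\medskip
For $m\geq1$, let $\theta_m\colon T\to S$ be the $S$-algebra homomorphism with $t\mapsto\lambda_m$. It commutes with $\sigma$, and $\theta_m(\mf{p}_n)\subseteq\mf{p}_n$ for all $n$.

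\begin{lemma}\label{lem:generic}
\begin{enumerate}
\item[\rm(a)] An ideal of $T$ which is contained in no $\mf{p}_n$ meets $G$.
\item[\rm(b)] If $f\in G$, then $\theta_m(f)\in G$ for all large $m$.
\end{enumerate}
\end{lemma}

\pf
(a) The ideal is generated by elements $f_1,\ldots,f_r$ of $P_N[t]$ for some $N$. Every coefficient of every $f_i$ is a coefficient of $\sum_i\lambda_{N+i}f_i$, so this element lies in no $\mf{p}_n$.

(b) Multiplying by an element of $\mathcal{U}$, we may assume that $f\in P_N[t]$. For $m>N$ the polynomials $f$ and $\theta_m(f)$ have the same coefficients.
\qed

\section{An Ore Set}\label{sec:ore}

We work inside the skew Laurent ring $T[u^{\pm1};\sigma]$, with the convention
\[
fu=u\sigma(f)\qquad(f\in T).
\]
This ring is a domain, graded by the powers of $u$, in which $t$ and the $\lambda_m$ are central. Let
\[
C=T[u;\sigma],\qquad \overline{C}=S[u;\sigma].
\]
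Both rings are noetherian. For $c\in C$ we write $c_0\in T$ for the constant term, so that $c\mapsto c_0$ is a homomorphism with kernel $uC=Cu$. We extend $\sigma$ and $\theta_m$ to $C$ by letting them fix $u$. Then $cu=u\sigma(c)$ for all $c\in C$, and $\theta_m\colon C\to\overline{C}$ is surjective with kernel $(t-\lambda_m)C$.

Let $\Gamma$ be the set of nonzero elements of $\overline{C}$ in which the lowest power of $u$ that occurs has its coefficient in $G$. Define
\[
\Sigma_0=\setmid{c\in C}{c_0\in G},\qquad
\Sigma_m=\theta_m^{-1}(\Gamma)\quad(m\geq1),\qquad
\Sigma=\bigcap_{m\geq0}\Sigma_m .
\]
These sets are multiplicatively closed and are stable under $\sigma^{\pm1}$. Observe that $u\in\Sigma_m$ for every $m\geq1$, whereas $u\notin\Sigma_0$. A typical element of $\Sigma$ is $(t-\lambda_1)+u$.

To see that these are Ore sets we start from a standard consequence of the Artin--Rees property (compare \cite[\S4.2]{MR}).

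\begin{lemma}\label{lem:lift}
Let $\Lambda$ be a noetherian domain, let $\tau$ be an automorphism of $\Lambda$, and let $z\in\Lambda$ satisfy $rz=z\tau(r)$ for all $r\in\Lambda$. Let $\Delta\subseteq\Lambda$ be the inverse image of an Ore set of $\Lambda/z\Lambda$. If $\tau(\Delta)=\Delta$, then $\Delta$ is an Ore set.
\end{lemma}

\pf
By symmetry we need only check the right Ore condition. Let $c\in\Delta$ and $r\in\Lambda$. We claim that for each $j\geq0$ there is $c'\in\Delta$ with $rc'\in c\Lambda+\Lambda z^{j}$. This is trivial for $j=0$. If $rc'=cb+wz^{j}$, choose $c''\in\Delta$ with $wc''\in c\Lambda+\Lambda z$. Then
\[
rc'\tau^{j}(c'')=cb\,\tau^{j}(c'')+wc''z^{j}\in c\Lambda+\Lambda z^{j+1},
\]
and the claim follows by induction.

The sets $I_j=\setmid{w\in\Lambda}{wz^{j}\in c\Lambda+r\Lambda}$ form an ascending chain of right ideals, so $I_j=I_{j-1}$ for some $j\geq1$. For this $j$, write $rc'=cb+wz^{j}$ with $c'\in\Delta$. Then $w\in I_j$, whence $wz^{j-1}=cb'+rr'$ for some $b',r'\in\Lambda$. Therefore $r(c'-r'z)=c(b+b'z)$, and $c'-r'z\in\Delta$.
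\qed

\begin{lemma}\label{lem:each}
For every $m\geq0$, the set $\Sigma_m$ is an Ore set in $C$.
\end{lemma}

\pf
Since $C/uC=T$ is commutative, Lemma \ref{lem:lift} with $z=u$ shows that $\Sigma_0$ is an Ore set in $C$. In the same way $\Gamma_0=\Sigma_0\cap\overline{C}$ is an Ore set in $\overline{C}$. Now $\Gamma=\bigcup_{j\geq0}\Gamma_0u^{j}=\bigcup_{j\geq0}u^{j}\Gamma_0$, and an equation $rc'=cb$ gives $r(c'u^{j})=(cu^{j})\sigma^{j}(b)$. Thus $\Gamma$ is right Ore in $\overline{C}$, and similarly left Ore. For $m\geq1$, apply Lemma \ref{lem:lift} to the central element $z=t-\lambda_m$ of $C$.
\qed

\medskip
An infinite intersection of Ore sets need not be Ore. As in the theory of localization at infinite sets of prime ideals \cite{Jategaonkar-book}, what is required is an intersection condition.

\begin{lemma}\label{lem:intersection}
A left or right ideal of $C$ which meets $\Sigma_m$ for every $m\geq0$ also meets $\Sigma$.
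\end{lemma}

\pf
Let $L$ be such a right ideal, and choose $c\in L\cap\Sigma_0$. By Lemma \ref{lem:generic}(b) there is $N$ such that $\theta_m(c_0)\in G$ for all $m>N$. For $1\leq m\leq N$ choose $c^{(m)}\in L\cap\Sigma_m$. Put $g=\prod_{m=1}^{N}(t-\lambda_m)$ and $g_m=g/(t-\lambda_m)$, and consider
\[
c'=cg+\sum_{m=1}^{N}c^{(m)}u\,g_m\in L .
\]
Its constant term is $c_0g\in G$, so $c'\in\Sigma_0$. If $m>N$, then $\theta_m(c')$ has constant term $\theta_m(c_0)\theta_m(g)\in G$, so $c'\in\Sigma_m$. If $1\leq m\leq N$, then $\theta_m(c')=\theta_m(c^{(m)})\,u\,\theta_m(g_m)\in\Gamma$, because $\theta_m(g_m)\in\mathcal{U}$. Hence $c'\in\Sigma$. For a left ideal, replace $c^{(m)}u$ by $uc^{(m)}$.
\qed

\medskip
Now set $d=u^{-1}a$, and let $B$ be the subring of $T[u^{\pm1};\sigma]$ generated by $C$ and $d$. It is a generalized Weyl algebra, with relations
\[
ud=a,\qquad du=\sigma(a),\qquad df=\sigma(f)d\quad(f\in T).
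\]
Thus $B=\bigoplus_{j\in\Z}B_j$, where $B_j=Tu^{j}=u^{j}T$ and $B_{-j}=Td^{j}=d^{j}T$ for $j\geq0$. For $b\in B_j$ and $f\in T$ we have $fb=b\sigma^{j}(f)$. If we filter $B$ by the subgroups $\bigoplus_{|j|\leq n}B_j$, the associated graded ring is a homomorphic image of a twofold skew polynomial extension of $T$ by automorphisms. Hence $B$ is noetherian \cite[1.2.9 and 1.6.9]{MR}.

\begin{proposition}\label{prop:ore}
The set $\Sigma$ is an Ore set in $B$.
\end{proposition}

\pf
Let $b\in B$ and $c\in\Sigma$. We must show that the right ideal $L=\setmid{r\in C}{br\in cB}$ of $C$ meets $\Sigma$. By Lemma \ref{lem:intersection} it is enough that it meet each $\Sigma_m$.

Let $m\geq1$, and choose $j\geq0$ with $bu^{j}\in C$. Lemma \ref{lem:each} gives $c'\in\Sigma_m$ with $bu^{j}c'\in cC$, and then $u^{j}c'\in L\cap\Sigma_m$.

It remains to treat $\Sigma_0$. Suppose that the lowest nonzero homogeneous component $b'$ of $b$ has degree $j<0$. The lowest component of $cb'$ is $c_0b'=b'\sigma^{j}(c_0)$, so $b\sigma^{j}(c_0)-cb'$ involves only degrees greater than $j$. Since $\sigma^{j}(c_0)\in G$, repeating this step yields $f\in G$ and $r\in C$ with $bf\in r+cB$. Choose $c'\in\Sigma_0$ with $rc'\in cC$. Then $fc'\in L\cap\Sigma_0$.

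The left Ore condition is proved in the same way, multiplying on the other side throughout.
\qed

\medskip
We can now define the ring of Theorem \ref{thm:general}:
\[
A=B\Sigma^{-1}=\Sigma^{-1}B .
\]
It is a $k$-algebra containing $R$. Being a two-sided Ore localization of a noetherian domain, it is a noetherian domain.

\section{Left Modules}\label{sec:left}

In this section we use the fact that $E$ has a least element.

\begin{proposition}\label{prop:left}
The ring $A$ is left primitive.
\end{proposition}

\pf
Let $W$ be a $\kappa$-vector space with basis $\setmid{e_n}{n\in\Z}$. The rules
\[
fe_n=f(n)e_n\quad(f\in T),\qquad ue_n=e_{n+1}
\]
define a $\kappa$-linear left action of $T[u^{\pm1};\sigma]$ on $W$, and $de_n=a(n)e_{n-1}$. Since $a(1)=0$, the span of the $e_n$ with $n\geq1$ is a $B$-submodule. We write the quotient as
\[
V=\bigoplus_{n\leq0}\kappa e_n .
\]
An element $c\in\Sigma$ preserves each of the finite dimensional spaces $\bigoplus_{-N\leq n\leq0}\kappa e_n$, and acts there by a triangular matrix with nonzero diagonal entries $c_0(n)$. So $c$ acts bijectively on $V$, and $V$ is a left $A$-module.

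We show that $V$ is simple. Let $V'$ be a nonzero submodule. Applying a suitable power of $u$ to a nonzero element of $V'$, we find that $V'\cap\kappa e_0\neq(0)$. An element $f\in T$ acts on $\kappa e_0$ as multiplication by $f(0)$. We claim that if $f(0)\neq0$, then some element of $A$ acts on $\kappa e_0$ as multiplication by $f(0)^{-1}$.

Indeed, the ideal $J=\mf{p}_0+fT$ lies in no $\mf{p}_n$, by Lemma \ref{lem:orbit}(b), and so it meets $G$ by Lemma \ref{lem:generic}(a). Thus the ideal $J+Cu$ of $C$ meets $\Sigma_0$. It meets every other $\Sigma_m$ because it contains $u$. By Lemma \ref{lem:intersection} it contains some $c\in\Sigma$. As $c_0\in J$, we have $c_0(0)=g(0)f(0)$ for some $g\in T$, and $gc^{-1}$ acts as claimed.

Since $\kappa$ is the field of fractions of $T/\mf{p}_0$, it follows that $\kappa e_0\subseteq V'$. Moreover $a(n)\neq0$ for all $n\leq0$, so applying powers of $d$ gives $V'=V$.

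Finally, a nonzero ideal of $A$ meets $B$ nontrivially, so it suffices to see that $V$ is faithful over $B$. Suppose that $b=\sum_j u^{j}f_j\in B$, with $f_j\in T$, annihilates $V$. For all sufficiently negative $n$ the equation $0=be_n=\sum_jf_j(n)e_{n+j}$ forces every $f_j(n)$ to vanish. By Lemma \ref{lem:orbit}(a), $b=0$.
\qed

\section{Right Modules}\label{sec:right}

We now show that $A$ has no faithful simple right module. For a right ideal $L$ of $C$, let $L_0$ denote the ideal of $T$ formed by the constant terms of the elements of $L$. Our first lemma exploits the action of the center.

\begin{lemma}\label{lem:center}
Let $M$ be a faithful simple right $A$-module, let $0\neq v\in M$, and let $L$ be the annihilator of $v$ in $C$. Then $L$ meets $\Sigma_m$ for every $m\geq1$, and $L_0\subseteq\mf{p}_n$ for some $n\in\Z$.
\end{lemma}

\pf
Let $m\geq1$. The central element $t-\lambda_m$ does not annihilate $M$, so $M=M(t-\lambda_m)=vA(t-\lambda_m)$. Hence $v=vbc^{-1}(t-\lambda_m)$ for some $b\in B$ and $c\in\Sigma$. Choose $j\geq0$ with $bu^{j}\in C$. Then $cu^{j}-bu^{j}(t-\lambda_m)$ lies in $L$, and its image under $\theta_m$ is $\theta_m(c)u^{j}\in\Gamma$. So $L$ meets $\Sigma_m$.

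The elements of $\Sigma$ are units of $A$, so $L$ does not meet $\Sigma$. By Lemma \ref{lem:intersection}, $L$ does not meet $\Sigma_0$. In other words $L_0\cap G=\emptyset$, and Lemma \ref{lem:generic}(a) applies.
\qed

\medskip
Next we specialize $t$ to an indeterminate which does not occur in the generators of $L$.

\begin{lemma}\label{lem:kernel}
If $M$ is a faithful simple right $A$-module, then $vu=0$ for some nonzero $v\in M$.
\end{lemma}

\pf
Suppose instead that $u$ acts injectively on $M$. Fix $0\neq v\in M$, and let $L$ and $n$ be as in Lemma \ref{lem:center}. For $r\in C$, the condition $ru\in L$ then implies $r\in L$.

Let $C_N=P_N[t][u;\sigma]$. Every element of $C$ can be carried into some $C_N$ by right multiplication by an element of $\mathcal{U}$, and the elements of $\mathcal{U}$ are units of $C$. Since $L$ is finitely generated, there is $N$ such that $L$ is generated by $L'=L\cap C_N$.

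Put $m=N+1$. The map $\theta_m$ is injective on $C_N$, where it merely renames $t$, and $P[u;\sigma]$ is the polynomial ring over $\theta_m(C_N)$ in the central indeterminates $\lambda_i$, $i>m$. Let $I$ be the right ideal of $P[u;\sigma]$ generated by $\theta_m(L')$. It consists of the polynomials in these indeterminates with coefficients in $\theta_m(L')$. Comparing coefficients, we obtain
\[
ru\in I\ \Longrightarrow\ r\in I\qquad(r\in P[u;\sigma]).\tag{\dag}
\]
Also $\theta_m(L)=I\overline{C}=\setmid{rw^{-1}}{r\in I,\ w\in\mathcal{U}}$.

By Lemma \ref{lem:center}, $\theta_m(L)$ meets $\Gamma$. As $\mathcal{U}\subseteq\Gamma$, the right ideal $I$ meets $\Gamma$ as well. So $I$ contains an element $cu^{j}$ with $c\in P[u;\sigma]$ and $c_0\in G$. By $(\dag)$ we have $c\in I\subseteq\theta_m(L)$. But then
\[
c_0\in\theta_m(L_0)\subseteq\theta_m(\mf{p}_n)\subseteq\mf{p}_n,
\]
which is impossible for an element of $G$.
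\qed

\medskip
On the left, $d$ moves a vector killed by $u$ in the negative direction along the orbit. On the right it moves such a vector in the positive direction, and here the fact that $E$ is infinite comes into play.

\begin{proposition}\label{prop:right}
The ring $A$ is not right primitive.
\end{proposition}

\pf
Suppose that $M$ is a faithful simple right $A$-module. The kernel of $u$ on $M$ is a $T$-submodule, since $fu=u\sigma(f)$, and it is nonzero by Lemma \ref{lem:kernel}. As $T$ is noetherian, we may choose $v\neq0$ with $vu=0$ whose annihilator $\mf{q}$ in $T$ is prime. We have $va=vud=0$, so Lemma \ref{lem:center} gives
\[
a\in\mf{q}\subseteq\mf{p}_n\quad\text{for some }n\in\Z .
\]

Since $vB_j=0$ for $j>0$, we have $vB=vT+Y$, where $Y=\sum_{j\geq1}vTd^{j}$. The $T$-module $vTd^{j}$ is annihilated by $\sigma^{-j}(\mf{q})$, which is not contained in $\mf{q}$ when $j\geq1$, by Lemma \ref{lem:orbit}(b). Because $\mf{q}$ is prime, each element of $Y$ is therefore killed by an element of $T\setminus\mf{q}$. No nonzero element of $vT\cong T/\mf{q}$ has this property, and so
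\[
vT\cap Y=(0).
\]
We shall use the simplicity of $M$ in the following form. If $0\neq v'\in M$, then $v=v'bc^{-1}$ for some $b\in B$ and $c\in\Sigma$, and $vc=vc_0$. Thus
\[
vg\in v'B\quad\text{for some }g\in G.\tag{\ddag}
\]

We first show that $\mf{q}=\mf{p}_n$. Suppose that $f\in\mf{p}_n$ and $vf\neq0$. By $(\ddag)$ there is $g\in G$ with $vg\in vfB\subseteq vfT+Y$. As $vT\cap Y=(0)$, we get $g\in fT+\mf{q}\subseteq\mf{p}_n$, a contradiction.

Since $E$ is unbounded above, there is $j\geq1$ with $n+j\in E$. This means that $\sigma^{j}(a)\in\mf{p}_n=\mf{q}$. The element $v'=vd^{j}$ then satisfies
\[
v'u=vd^{j-1}\sigma(a)=v\sigma^{j}(a)d^{j-1}=0,
\]
and hence $v'B=\sum_{i\geq0}v'Td^{i}\subseteq Y$. If $v'$ were nonzero, $(\ddag)$ would give $g\in G$ with $vg\in vT\cap Y=(0)$, although $g\notin\mf{q}$. So $vd^{j}=0$.

It follows that $vB=\sum_{0\leq i<j}vB_{-i}$. For $i<j$ we have $vB_{-i}u^{j}\subseteq vB_{j-i}=0$, and so $vBu^{j}=0$. Every element of $M$ has the form $vbc^{-1}$ with $b\in B$ and $c\in\Sigma$, and
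\[
vbc^{-1}u^{j}=vbu^{j}\sigma^{j}(c)^{-1}=0 .
\]
Thus $u^{j}$ annihilates $M$, contrary to faithfulness.
\qed

\medskip
Propositions \ref{prop:left} and \ref{prop:right} prove Theorem \ref{thm:general}.

\section{Examples}\label{sec:examples}

It remains to exhibit one-sided systems. In positive characteristic, Lech's recurrence \cite{Lech} provides a very small one.

\begin{proposition}\label{prop:lech}
Let $k$ be a field of characteristic $p>0$, and let $s\in k$ be transcendental over $\mathbb{F}_p$. Then
\[
R=k[x,y],\quad \sigma(x)=sx,\quad \sigma(y)=(1-s)y,\quad \mf{m}=(x-1,\,y-1),\quad a=x+y-1
\]
is a one-sided system over $k$.
\end{proposition}

\pf
If $f=\sum f_{ij}x^{i}y^{j}$, then $\sigma^{n}(f)\equiv\sum f_{ij}\,(s^{i}(1-s)^{j})^{n}$ modulo $\mf{m}$. The scalars $s^{i}(1-s)^{j}$ are distinct, so a Vandermonde determinant gives condition (i). The set $E$ consists of those $n$ with $s^{n}+(1-s)^{n}=1$, and so it contains $1,p,p^{2},\ldots$. It does not contain $0$. Nor does it contain any $n<0$, since the left side then has a pole at $s=0$.
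\qed

\medskip
In characteristic zero we must look beyond affine algebras. Indeed, Bell \cite{Bell-SML} proved that in that characteristic the times at which an orbit of an automorphism of an affine variety visits a subvariety form a finite union of two-sided arithmetic progressions, together with a finite set. We instead force the desired visits by adjoining indeterminates, in the spirit of Nagata's examples \cite[Appendix]{Nagata}.

\begin{proposition}\label{prop:anyfield}
There is a one-sided system over every field $k$.
\end{proposition}

\pf
Let $E=\{1,2,4,8,\ldots\}$. If $i\neq i'$, there are only finitely many integers $n$ for which both $i+n$ and $i'+n$ lie in $E$. Let $U$ be the polynomial ring over $k$ in the indeterminates
\[
x_n,\ y_n\ \ (n\in\Z),\qquad a_i\ \ (i\in\Z),\qquad \mu_j\ \ (j\geq1),
\]
and let $F$ be its field of fractions. Define a $k$-automorphism $\sigma$ of $F$ by
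\[
\sigma(x_n)=x_{n-1},\qquad\sigma(y_n)=y_{n-1},\qquad\sigma(a_i)=a_{i+1},\qquad\sigma(\mu_j)=\mu_j .
\]
When $i+n\in E$, put $\alpha_{i,n}=(a_i-y_n)/x_n$, so that $a_i=\alpha_{i,n}x_n+y_n$.

Fix $n$, and in the list of indeterminates replace $a_i$ by $\alpha_{i,n}$ whenever $i+n\in E$. The new list is again algebraically independent, and it generates a polynomial ring $U_n\supseteq U$ with $U_n[x_n^{-1}]=U[x_n^{-1}]$. Let $O_n$ be the localization of $U_n$ at the prime $(x_n,y_n)$. Thus
\[
O_n=K_n[x_n,y_n]_{(x_n,y_n)},
\]
where $K_n$ is the field generated over $k$ by the remaining members of the new list. In particular $O_n$ is a noetherian local ring with unique factorization, and $\sigma(O_n)=O_{n-1}$. We set
\[
R=\bigcap_{n\in\Z}O_n,\qquad \mf{m}_n=R\cap(x_n,y_n)O_n,\qquad \mf{m}=\mf{m}_0,\qquad a=a_0 .
\]
Then $\sigma$ restricts to an automorphism of $R$. For $n'\neq n$ the element $x_n$ is a unit of $O_{n'}$, so $U_n\subseteq R$. Consequently $O_n=R_{\mf{m}_n}$. If $i+n\notin E$, then $a_i$ is a unit of $O_n$; otherwise $a_i\in\mf{m}_n$. Taking $n=0$, we see that condition (ii) holds, with the set $E$ we started from.

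Let $\nu_i$ be the valuation of $F$ given by the prime element $a_i$ of $U$. We need two facts.
\begin{enumerate}
\item[(1)] If $0\neq f\in F$, then $f\prod_i a_i^{-\nu_i(f)}$ is a unit of $O_n$ for all but finitely many $n$.
\item[(2)] If $i+n\in E$, then $a_i$ is a prime element of $O_n$, and the corresponding valuation is $\nu_i$. In particular $\nu_i\geq0$ on $R$.
\end{enumerate}
For (1) we may assume that $f\in U$ and that $f$ is divisible by no $a_i$. For all but finitely many $n$, the polynomial $f$ involves neither $x_n$ nor $y_n$, and involves at most one $a_i$ with $i+n\in E$. The residue of $f$ in $K_n$ is then obtained by setting this $a_i$, if there is one, equal to zero, and so it is nonzero. For (2), note that $a_i=\alpha_{i,n}x_n+y_n$ is a prime element of $U_n$ which does not divide $x_n$. As $U_n[x_n^{-1}]=U[x_n^{-1}]$, the rings $U$, $U_n$ and $O_n$ have the same localization at $(a_i)$.

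By (1), a nonzero element of $R$ is a unit of $O_n$ for all sufficiently negative $n$. This gives condition (i), and it remains to prove that $R$ is noetherian.

We claim that every nonzero ideal $I$ of $R$ has a finite subset $X$ with $XO_n=IO_n$ for all $n$. Let $e_i$ be the least value of $\nu_i$ on $I$. A nonzero element of $I$ has $\nu_i=0$ for all but finitely many $i$, so there is a finite set $X$ of nonzero elements of $I$ on which every $\nu_i$ attains the value $e_i$. Let $H$ be the finite set of those $i$ for which $\nu_i$ is not identically zero on $X$. For all but finitely many $n$, the conclusion of (1) holds for each $f\in X$, and at most one $i\in H$ satisfies $i+n\in E$. If there is no such $i$, then $XO_n=O_n$. If there is one, then $XO_n=a_i^{e_i}O_n$, and this contains $I$ by (2). So $XO_n=IO_n$ with finitely many exceptions, and we remove these by enlarging $X$, using that each $O_n$ is noetherian. This proves the claim.

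Next, let $J$ be an ideal of $R$ contained in no $\mf{m}_n$. By the claim there are $g_1,\ldots,g_r\in J$ such that no $\mf{m}_n$ contains all of them. Choose $N$ such that the $g_l$ involve no $\mu_j$ with $j>N$. Their residues in any $K_n$ do not involve these indeterminates either. Hence $\sum_l\mu_{N+l}g_l\in J$ has nonzero residue in every $K_n$, and is a unit of $R$. So $J=R$.

Finally, let $I$ and $X$ be as in the claim, and let $g\in I$. Since $O_n=R_{\mf{m}_n}$, the ideal $\setmid{r\in R}{rg\in XR}$ is contained in no $\mf{m}_n$, and so it is all of $R$. Therefore $I=XR$, and $R$ is noetherian.
\qed

\medskip
Theorem \ref{thm:main} now follows from Proposition \ref{prop:anyfield} and Theorem \ref{thm:general}. The opposite ring is, of course, right primitive and not left primitive.

Our construction inverts infinitely many elements, and Lemma \ref{lem:center} depends on the central elements $t-\lambda_m$, which are not units of $A$. It therefore leaves the following refinements open.

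\begin{question}
Must a left primitive noetherian $k$-algebra be right primitive if it is finitely generated over $k$? What if its extended center is $k$?
\end{question}

\begin{thebibliography}{99}

\bibitem{Bavula}
V.~V. Bavula, Generalized Weyl algebras and their representations, \emph{St. Petersburg Math. J.} 4 (1993), 71--92.

\bibitem{Bell-SML}
J.~P. Bell, A generalised Skolem--Mahler--Lech theorem for affine varieties, \emph{J. London Math. Soc.} (2) 73 (2006), 367--379.

\bibitem{Bell-survey}
J.~P. Bell, On the importance of being primitive, arXiv:2008.06605.

\bibitem{BFP}
J.~Bell, J.~Farina, and C.~Pendergrass-Rice, Stably just infinite rings, \emph{J. Algebra} 319 (2008), 2533--2544.

\bibitem{Bergman}
G.~M. Bergman, A ring primitive on the right but not on the left, \emph{Proc. Amer. Math. Soc.} 15 (1964), 473--475.

\bibitem{GH}
R.~Gilmer and W.~Heinzer, The Noetherian property for quotient rings of infinite polynomial rings, \emph{Proc. Amer. Math. Soc.} 76 (1979), 1--7.

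\bibitem{GW}
K.~R. Goodearl and R.~B. Warfield, Jr., \emph{An Introduction to Noncommutative Noetherian Rings}, second edition, Cambridge University Press, 2004.

\bibitem{Irving}
R.~S. Irving, Noetherian algebras and Nullstellensatz, in \emph{S\'eminaire d'Alg\`ebre Paul Dubreil}, Lecture Notes in Math. 740, Springer, 1979, 80--87.

\bibitem{Jategaonkar}
A.~V. Jategaonkar, A counter-example in ring theory and homological algebra, \emph{J. Algebra} 12 (1969), 418--440.

\bibitem{Jategaonkar-book}
A.~V. Jategaonkar, \emph{Localization in Noetherian Rings}, Cambridge University Press, 1986.

\bibitem{Jordan}
D.~A. Jordan, Primitivity in skew Laurent polynomial rings and related rings, \emph{Math. Z.} 213 (1993), 353--371.

\bibitem{Lech}
C.~Lech, A note on recurring series, \emph{Ark. Mat.} 2 (1953), 417--421.

\bibitem{Martindale}
W.~S. Martindale, III, Lie isomorphisms of prime rings, \emph{Trans. Amer. Math. Soc.} 142 (1969), 437--455.

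\bibitem{MR}
J.~C. McConnell and J.~C. Robson, \emph{Noncommutative Noetherian Rings}, revised edition, American Mathematical Society, 2001.

\bibitem{Nagata}
M.~Nagata, \emph{Local Rings}, Interscience, 1962.

\end{thebibliography}

\end{document}
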